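\documentclass[10pt,fleqn]{article}
\usepackage{mathptmx}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BigO}{\mathcal{O}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\Avg}{\mathcal{A}}
\newcommand{\mah}{\mathfrak{m}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\injrad}{\mathrm{injrad}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\qf}{\mathrm{qf}}
\newcommand{\VR}{V_{\mathrm{ren}}}
\newcommand{\new}{\mathrm{new}}
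\newcommand{\detp}{{\det}'}
\newcommand{\co}{\colon\thinspace}

\begin{document}

\title{\textbf{Torsion in thick $3$--manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, along sequences of closed hyperbolic $3$--manifolds whose injectivity radii tend to infinity, the possible limits of analytic torsion per unit volume are exactly the numbers in $[0,1/6\pi]$. The same holds for the logarithm of the torsion in homology.
\end{abstract}

\bigskip

\noindent
Let $M$ be a closed oriented hyperbolic $3$--manifold, let $\Delta_j$ be its Laplacian on $j$--forms, and let $\detp \Delta_j$ be the regularized product of the nonzero eigenvalues. The (logarithmic) \textit{analytic torsion} of $M$ is
\[
\tau(M)=\frac12\sum_{j=0}^3(-1)^j j\log\detp\Delta_j=\frac12\log\detp\Delta_1-\frac32\log\detp\Delta_0 .
\]
Write $\tor(M)$ for the logarithm of the order of the torsion subgroup of $H_1(M;\ZZ)$. The \textit{regulator} $\reg(M)$ is the covolume of $H^1(M;\ZZ)$ in the space of harmonic $1$--forms with its $L^2$--norm. The theorem of Cheeger \cite{Cheeger} and M\"uller \cite{Muller} says that
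\begin{equation}\label{CM}
\tau(M)=\tor(M)+2\log\reg(M)-\log\vol(M),
\end{equation}
see \cite{BD}. With this sign convention, the $L^2$--torsion of $\HH^3$ is $1/6\pi$ per unit volume \cite{Luck}.

One might then expect that $\tau(M)/\vol(M)$ is near $1/6\pi$ whenever $M$ looks like $\HH^3$ on a large scale. The analogous statement holds for Betti numbers, and for torsion with strongly acyclic coefficients \cite{BV,ABB}. The expectation lies behind the conjecture of Bergeron and Venkatesh \cite{BV} that $\tor/\vol$ tends to $1/6\pi$ in congruence towers. L\^e \cite{Le} proved the upper bound in that conjecture for arbitrary exhaustive towers. In Section 8 of \cite{ABB}, Ab\'ert, Bergeron, Biringer, Gelander, Nikolov, Raimbault, and Samet pose the convergence problem for $\tau/\vol$ along sequences that Benjamini--Schramm converge to $\HH^3$ with injectivity radius bounded below.

Brock and Dunfield \cite{BD} built integer homology spheres whose injectivity radius is large at \textit{most} points, and for these $\tau/\vol$ tends to zero. Bader, Gelander, and Sauer \cite{BGS} obtained every limit in $[0,\infty]$ under the same hypothesis, by Dehn filling. Both constructions adjust the homology in a region containing short geodesics, and so they leave open the case where the injectivity radius is large \textit{everywhere}. As far as we know, no such sequence had been shown to violate the prediction, and none had been shown to satisfy it. We determine what happens.

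\begin{theorem}\label{Main.theorem}
For every $\alpha$ in $[0,1/6\pi]$ there are closed hyperbolic $3$--manifolds $M_i$ with
\[
\injrad(M_i)\to\infty,\qquad \frac{\tau(M_i)}{\vol(M_i)}\to\alpha,\qquad\text{and}\qquad \frac{\tor(M_i)}{\vol(M_i)}\to\alpha .
\]
Conversely, if $\injrad(M_i)\to\infty$, then every limit point of either ratio lies in $[0,1/6\pi]$.
\end{theorem}

In particular, the convergence problem has a negative answer, even under the strongest hypothesis on the injectivity radius.

Here is an outline of the construction.

Kent and Minsky \cite{KM} observed that two hyperbolic ends with the same conformal boundary are exponentially close along their Epstein surfaces. So a quasifuchsian manifold may be sewn into the deep collar of a totally geodesic boundary, and the result is nearly hyperbolic. The error does not depend on the quasifuchsian manifold. We use this to glue the two boundary surfaces of a manifold $C$ by a mapping class $h$, with control of the geometry that is uniform in $h$.

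We take $C$ to be a \textit{mirror}. This is the double of a manifold $W$ along half of its boundary, where $W$ has deep collars, has no short geodesics, and is a product as far as most of its rational homology can tell. The homology of the glued manifold is then essentially that of the mapping torus of $h$, which depends only on the conjugacy class of $h$. The volume is essentially that of a quasifuchsian convex core, and this grows when $h$ is conjugated. So conjugation lowers the ratio of torsion to volume by as much as we like.

It remains to find $h$ for which the ratio starts near $1/6\pi$. Zograf's formula for the determinant of the Laplacian shows that, on average over a large circle in a Teichm\"uller disk, homology is stretched at a rate at least $1/6\pi$ times the rate at which volume is created. We follow a random path that avoids the cusps of a Teichm\"uller curve and nearly retains this average.

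\medskip
\noindent\textbf{Earlier ideas.}
The device of running out along a pseudo-Anosov and back, gaining volume but no homology, is due to Brock and Dunfield \cite{BD}. They turn around at a Dehn twist, and the mirror replaces that twist. Proposition \ref{Acyclic.proposition} is a variant of the theorem of Friedl and Kim \cite{FK} that taut sutured manifolds are twisted homology products. Averaging Hodge norms over circles is the method of Kontsevich and Forni \cite{Forni}. Eskin, Kontsevich, and Zorich \cite{EKZ} combined it with determinants of Laplacians, and Kojima and McShane \cite{KoM} used renormalized volume to compare volume with entropy.

\medskip
\noindent\textbf{Limitations.}
Our construction does not produce covers of a fixed manifold, so it does not decide the conjectures about towers in \cite{BV,BD,Le}. Our manifolds also have positive first Betti number, although their regulators are negligible. We do not know whether there are integer homology spheres of arbitrarily large injectivity radius.

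\medskip
\noindent\textbf{Notation.}
Throughout, $S$ is the closed oriented surface of genus two, and $\Teich(S)$ carries the Teichm\"uller metric $d$. We write $\qf(Z,X)$ for the quasifuchsian manifold with conformal boundary $Z\sqcup X$, suppressing orientations. Covers of $S$ may be disconnected. If $f$ is a linear map with eigenvalues $\lambda_i$, its \textit{Mahler measure} is $\mah(f)=\sum\max\{0,\log|\lambda_i|\}$. For a homeomorphism of a surface, $\mah$ refers to the action on first homology.

\section{The gluing theorem of Kent and Minsky}

There is a compact hyperbolic $3$--manifold with totally geodesic boundary of genus two \cite[Section 3.3]{Thurston}. Let $M_*$ be its double, and let $Y$ in $\Teich(S)$ be the totally geodesic surface along which we doubled.

Suppose that $M_0$ is a finite cover of $M_*$ in which $Y$ lifts to a nonseparating surface. Cutting along this lift gives a manifold $W_0$ with boundary $Y_-\sqcup Y_+$. Let $C_0$ be the double of $W_0$ along $Y_-$, so that $\partial C_0$ consists of two copies of $Y_+$. For $h$ in $\Mod(S)$, let $P_0(h)$ be the closed manifold obtained by identifying these copies by $h$.

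\begin{theorem}[Kent--Minsky, Tian]\label{KM.theorem}
Given $\epsilon>0$, the following holds for all sufficiently large $n$. Suppose that $Y$ has an embedded collar of depth $2n$ on both sides in $M_0$. Then, for every $h$, the manifold $P_0(h)$ has a metric $\eta$ in which it is the union of
\begin{enumerate}
\item the part of $\qf(Y,hY)$ between its two Epstein surfaces at time $n$;
\item the complement in $C_0$ of the $(n+3)$--neighborhood of $\partial C_0$; and
\item two layers $S\times[n,n+3]$, each lying in a region $S\times[n/2,2n]$ on which $\eta$ is $2$--bilipschitz to the fuchsian metric $\mathrm{d}t^2+\cosh^2 t\cdot Y$.
\end{enumerate}
The metric $\eta$ is $(1+\epsilon)$--bilipschitz to a hyperbolic metric on $P_0(h)$.\qed
\end{theorem}

\noindent
To obtain this statement, apply Theorem 4 of \cite{KM} at each end of $\qf(Y,hY)$. That theorem is stated for one end, but its interpolation takes place within the layer. The resulting metric has sectional curvatures $-1+\BigO(e^{-2n})$, and its traceless Ricci tensor has $L^2$--norm $\BigO(e^{-n})$. The constants depend only on $Y$. The layers miss the thin part, and so Tian's theorem \cite[Theorem 3]{KM} provides a hyperbolic metric within $\BigO(e^{-n})$ of $\eta$. See also \cite{HJ}.

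\section{Quasifuchsian manifolds along a Teichm\"uller disk}

Let $\VR(Z,X)$ be the renormalized volume of $\qf(Z,X)$. We use the following properties, see \cite{KS,Schlenker,TT}. The function $\VR$ is lipschitz in each variable, invariant under $\Mod(S)$, and multiplicative under finite covers. It differs from the volume of the convex core by a bounded amount. It differs from the volume between the Epstein surfaces at time $n$ by an amount bounded in terms of $n$. Finally, $i\partial\bar\partial\,\VR(Z,\cdot\,)$ is a fixed positive multiple of the Weil--Petersson form.

Fix a square--tiled surface of genus two and let $\DD\subset\Teich(S)$ be its Teichm\"uller disk. Fix a torsion--free subgroup $\Gamma$ of $\Mod(S)$ that acts on $\DD$ as a lattice, and a point $X_0$ in $\DD$. For $X$ in $\DD$ and $h$ in $\Gamma$, put
\[
V(X)=\VR(X_0,X),\qquad V(h)=V(hX_0),\qquad |h|=d(X_0,hX_0).
\]
In the setting of Theorem \ref{KM.theorem}, we have
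\begin{equation}\label{ModelVolume}
\vol(P_0(h),\eta)=V(h)+\BigO(1),
\end{equation}
where the constant depends on $M_0$ and $n$ but not on $h$.

Call $h$ \textit{$K$--bounded} if the geodesic $[X_0,hX_0]$ stays within distance $K$ of the orbit $\Gamma X_0$.

\begin{lemma}\label{Bounded.lemma}
Let $K$ and $r$ be positive. There is a characteristic subgroup $\Pi$ of finite index in $\pi_1(S)$ whose nontrivial elements have length greater than $r$ in $\qf(Y,hY)$ for every $K$--bounded $h$. Moreover, $V(h)\to\infty$ as $|h|\to\infty$ through $K$--bounded elements.
\end{lemma}

\begin{proof}
The geodesics $[X_0,hX_0]$ lie in a fixed thick part of $\Teich(S)$. By Rafi \cite{Rafi}, the subsurface projections of the pair $(X_0,hX_0)$ are uniformly bounded, and hence so are those of $(Y,hY)$. By Minsky \cite{Minsky01}, the manifolds $\qf(Y,hY)$ have injectivity radius bounded below in terms of $K$.

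Consider a closed geodesic of length at most $r$ in one of these manifolds. It passes within a bounded distance of a pleated surface homotopic to the inclusion of $S$, by the Filling Theorem \cite{Canary}. Given the bound on injectivity radius, lifts of such surfaces to $\HH^3$ are uniformly proper \cite[Section 4]{Minsky93}. So our curve has bounded length on a uniformly thick hyperbolic surface. By Mumford's compactness theorem, it lies in one of finitely many $\mathrm{Aut}(\pi_1(S))$--orbits, determined by $K$ and $r$. Residual finiteness provides a $\Pi$ that misses these orbits.

Thick Teichm\"uller geodesics project to uniform quasigeodesics in the curve complex \cite{RS}. So the distance between $X_0$ and $hX_0$ in the pants graph tends to infinity with $|h|$, and so does $V(h)$, by Brock's theorem \cite{Brock}.
\end{proof}

\section{Mirrors}

\subsection{Twisted homology products}

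A homomorphism $\varphi$ from a fundamental group to $\ZZ$ defines a local system with fiber $\QQ(t)$, on which $\gamma$ acts by $t^{\varphi(\gamma)}$.

\begin{proposition}\label{Acyclic.proposition}
Let $n$ and $r$ be positive, and let $\Pi$ be a characteristic subgroup of finite index in $\pi_1(S)$. There is a cover $M_0$ in which $Y$ is nonseparating with a collar of depth $2n$, a connected finite cover $W'\to W_0$, and a homomorphism $\varphi\co\pi_1(W')\to\ZZ$ with the following properties. Here $R'_\pm$ denotes the preimage of $Y_\pm$.
\begin{enumerate}
\item Every closed geodesic in $W'$ is longer than $r$, and the group of each component of $R'_\pm$ lies in $\Pi$.
\item The map $\varphi$ is nontrivial on each component of $\partial W'$, and both maps
\[
H_1(R'_\pm;\QQ(t))\to H_1(W';\QQ(t))
\]
are isomorphisms.
\end{enumerate}
\end{proposition}

\begin{proof}
The quasiconvex subgroup $\pi_1(Y)$ is a virtual retract of $\pi_1(M_*)$, and in particular separable \cite{Agol13,HW}. So there is a finite cover $M_0$ in which $Y$ has a collar of depth $2n$ and $\pi_1(M_0)$ retracts onto $\pi_1(Y)$. The retraction shows that $[Y]\neq0$, and so $Y$ is nonseparating. As $Y$ has genus two and $M_0$ is hyperbolic, $Y$ realizes the Thurston norm of its class.

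Given a finite cover $M_1\to M_0$, let $Y_1$ be the preimage of $Y$ and let $\sigma$ be the dual cohomology class. By Agol \cite{Agol08,Agol13}, we may choose $M_1$ so that $\sigma$ lies in the closure of a fibered cone. This persists in further covers. So we may also assume that all closed geodesics of $M_1$ are longer than $r$, and that $\pi_1(M_1)$ lies in the preimage of $\Pi$ under the retraction. The retraction shows as well that $b_1(M_1)\geq4$ and that $H^1(M_1)$ restricts nontrivially to each component of $Y_1$.

The Thurston norm is multiplicative under covers \cite{Gabai}, so the norm of $\sigma$ is $x=|\chi(Y_1)|$. The Alexander and Thurston norms agree on fibered classes \cite{McMullen}, and hence on $\sigma$. Let $\Delta$ be the multivariable Alexander polynomial of $M_1$. Choose $\varphi$ in $H^1(M_1;\ZZ)$ that is nontrivial on each component of $Y_1$ and takes distinct values on the monomials of $\Delta$. The substitution $\gamma\mapsto t^{\varphi(\gamma)}s^{\sigma(\gamma)}$ then carries $\Delta$ to a polynomial $\Delta(t,s)$ of breadth $x$ in $s$.

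Let $F=\QQ(t)$. The Alexander ideal of $M_1$ is the product of $(\Delta)$ with a power of the augmentation ideal \cite[Section 5]{McMullen}. The augmentation ideal generates the unit ideal of $F[s^{\pm1}]$, since some $\gamma$ has $\sigma(\gamma)=0$ and $\varphi(\gamma)\neq0$. So $H_1(M_1;F[s^{\pm1}])$ is a torsion module of order $\Delta(t,s)$.

Let $W_1$ be $M_1$ cut along $Y_1$. With coefficients in $F$, the homology of $Y_1$ is concentrated in degree one, where it has dimension $x$. The two inclusions $\iota_\pm$ of $Y_1$ into $W_1$ give an exact sequence
\[
H_1(Y_1;F)[s^{\pm1}]\xrightarrow{\ \iota_- -s\,\iota_+\ }H_1(W_1;F)[s^{\pm1}]\longrightarrow H_1(M_1;F[s^{\pm1}])\longrightarrow0 .
\]
The last term is torsion, so $\dim H_1(W_1;F)\leq x$. The reverse inequality holds because $\chi(W_1)=-x$ and $H_3(W_1;F)=0$. So $\iota_- -s\,\iota_+$ is an $x\times x$ matrix whose determinant has breadth $x$ in $s$. The extreme coefficients of this determinant are $\pm\det\iota_\pm$, and we conclude that both $\iota_\pm$ are invertible. Any component $W'$ of $W_1$ will now serve.
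\end{proof}

\subsection{Doubling}\label{Doubling.section}

Let $N$ be a large prime, and let $W\to W'$ be the cyclic cover defined by $\varphi$ modulo $N$. Let $R_\pm$ be the preimage of $R'_\pm$. The deck group $\ZZ/N$ preserves each component of $R_\pm$. Whenever $\ZZ/N$ acts on a space, we call the invariant part of its rational homology or cohomology \textit{old}, and the invariant complement of this part \textit{new}.

After complexifying, the new part is the sum of the homology groups obtained by setting $t$ equal to a nontrivial $N$th root of unity. The ranks of the matrices that compute these groups and the maps between them are constant outside a finite set of values of $t$. So, for $N$ large, both inclusions $R_\pm\to W$ induce isomorphisms on the new part of $H_1$.

The \textit{mirror} $C$ is the double of $W$ along $R_-$. Write $R=R_+$, and let $\iota$ and $\bar\iota$ be the two inclusions of $R$ into $\partial C$. There is no new homology in degree zero, and so the Mayer--Vietoris sequence shows that
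\begin{equation}\label{Mirror}
\iota\text{ and }\bar\iota\text{ induce the same isomorphism }H_1(R;\QQ)_{\new}\to H_1(C;\QQ)_{\new}.
\end{equation}

Suppose that $h$ has a lift $\tilde h\co R\to R$ commuting with $\ZZ/N$. Gluing the two halves of $\partial C$ by $\tilde h$ gives a finite cover $P$ of $P_0(h)$. The group $\ZZ/N$ acts freely on $P$, and we call the quotient $P'$. Let $P_k$ be the cyclic cover of $P$ formed from a necklace of $k$ copies of $C$, and let $P'_k$ be the corresponding cover of $P'$.

\subsection{Bounds on torsion and regulators}

The following crude estimate is well known.

\begin{lemma}\label{Crude.lemma}
There is a constant $A_0$ such that every closed hyperbolic $3$--manifold $M$ with $\injrad(M)\geq1$ satisfies
\[
b_1(M),\ \ \tor(M),\ \ |\log\reg(M)|\ \leq\ A_0\vol(M).
\]
\end{lemma}

\begin{proof}
Take a triangulation of bounded geometry with $\BigO(\vol(M))$ simplices. This bounds $b_1$, and Hadamard's inequality bounds $\tor$. The de Rham and Whitney maps show that the $L^2$--norm on $H^1(M;\RR)$ is uniformly comparable to the quotient of the $\ell^2$--norm on cocycles. In the latter norm, the covolume of $H^1(M;\ZZ)$ is $\covol(Z^1)/\covol(B^1)$, where $Z^1$ and $B^1$ are the lattices of integral cocycles and coboundaries. Both covolumes are at least one. The lattice $B^1$ is spanned by vectors of bounded length. The lattice $Z^1$ has the same covolume as its integral orthogonal complement, which is rationally spanned by integral vectors of bounded length. So Hadamard's inequality bounds both covolumes by $e^{\BigO(\vol(M))}$.
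\end{proof}

Let $\mah_\new(\tilde h)$ be the Mahler measure of $\tilde h$ on $H_1(R;\QQ)_\new$.

\begin{proposition}\label{Necklace.proposition}
There is a constant $B$, depending on $W$ but not on $h$, such that the following holds. If $P'$ is hyperbolic with $\injrad(P')\geq1$, then, as $k$ tends to infinity through primes,
\begin{align}
\limsup\Big|\frac{\tor(P_k)}{k}-\mah_\new(\tilde h)\Big|&\leq \frac{A_0}{N}\vol(P)+B,\label{TorsionEstimate}\\
\limsup\frac{|\log\reg(P_k)|}{k}&\leq \frac{A_0(1+\log N)}{N}\vol(P).\label{RegulatorEstimate}
\end{align}
\end{proposition}

\begin{proof}
The torsion subgroup of $H_1(P_k;\ZZ)$ is that of the cokernel of
\[
\Phi\co H_1(R;\ZZ)^k\to H_1(C;\ZZ)^k,\qquad (x_j)\mapsto(\iota x_j-\bar\iota\tilde h x_{j-1}).
\]
Discarding the torsion of $H_1(C;\ZZ)$ changes the logarithm of its order by $\BigO(k)$.

Given a rational linear map $\Phi$ and lattices $E$ and $E'$ in its source and target, consider the ratio $\covol(\Phi E)/\covol(E'\cap\mathrm{im}\,\Phi)$. When $\Phi E\subset E'$, this is the order of the torsion of the cokernel. Replacing $E$ or $E'$ with a sublattice of index $q$ changes the ratio by a factor of at most $q$. So we may replace the lattices in $H_1(R;\QQ)$ and $H_1(C;\QQ)$ with any others that do not depend on $h$, at the cost of a further $\BigO(k)$ in the logarithm.

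We choose lattices that are direct sums of old and new parts. On the old parts we use the integral homology of the quotients of $R$ and $C$ by $\ZZ/N$, modulo torsion. The old block of $\Phi$ then contributes $\tor(P'_k)+\BigO(k)$. On the new parts we use $E=H_1(R;\ZZ)\cap H_1(R;\QQ)_\new$ and $\iota E$. By \eqref{Mirror}, the new block has cokernel $E/(1-\tilde h^k)E$. The logarithm of the order of the torsion of this group is $k\,\mah_\new(\tilde h)+o(k)$, see \cite{SW} or \cite[Section 7]{BV}. So
\[
\tor(P_k)=k\,\mah_\new(\tilde h)+\tor(P'_k)+\BigO(k)+o(k),
\]
where the constant in $\BigO(k)$ depends only on $W$. As $\vol(P'_k)=k\vol(P)/N$, Lemma \ref{Crude.lemma} gives \eqref{TorsionEstimate}.

The old and new parts of $H^1(P_k;\RR)$ are orthogonal. So $\reg(P_k)$ is the product of two covolumes: that of the lattice of old integral classes, and that of the projection of $H^1(P_k;\ZZ)$ to the new part.

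The first lattice contains the pullback of $H^1(P'_k;\ZZ)$, and the quotient is killed by $N$, by the transfer. Pulling back multiplies norms by $\sqrt N$. So the logarithm of the first covolume is within $b_1(P'_k)\log N$ of $\log\reg(P'_k)$.

The new part of $H^1(P_k;\QQ)$ is dual to the cokernel of $1-\tilde h^k$ on $E\otimes\QQ$. For large primes $k$, this cokernel has the same dimension as it does for $k=1$, and so every new class is pulled back from $P$. The second lattice thus has bounded rank. It contains the pullback of the new integral classes of $P$, with quotient killed by $Nk$. Pulling back multiplies norms by $\sqrt k$, so the logarithm of the second covolume is $\BigO(\log k)$. Lemma \ref{Crude.lemma} now gives \eqref{RegulatorEstimate}.
\end{proof}

\section{Determinants and Mahler measures}

\subsection{Heat traces}

Let $M$ be a closed connected hyperbolic manifold of dimension two or three. Let $\theta_j(t)$ be the trace of $e^{-t\Delta_j}$, and let $p_j(t)$ be the pointwise trace of the corresponding heat kernel on hyperbolic space. Splitting the Mellin transform at $t=1$ gives
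\begin{equation}\label{Mellin}
\begin{split}
\log\detp\Delta_j=c_j\vol(M)+\gamma_{\mathrm E}\,b_j(M)&-\int_0^1\big(\theta_j(t)-\vol(M)p_j(t)\big)\frac{\mathrm dt}{t}\\
&-\int_1^\infty\big(\theta_j(t)-b_j(M)\big)\frac{\mathrm dt}{t},
\end{split}
\end{equation}
where $\gamma_{\mathrm E}$ is Euler's constant and $c_j$ depends only on the dimension.

Suppose that $\injrad(M)$ is bounded below, and let constants depend on this bound. Standard heat kernel estimates \cite{BV,ABB} give
\begin{equation}\label{SmallTime}
|\theta_j(t)-\vol(M)p_j(t)|=\BigO\big(\vol(M)e^{-c/t}\big)\qquad\text{for }t\leq1 .
\end{equation}
They also show that $\theta_j(t)/\vol(M)\to p_j(t)$ for each $t$ as $\injrad(M)\to\infty$. On functions, we have in addition
\begin{equation}\label{LargeTime}
\theta_0(t)-1=\BigO\big(\vol(M)/\sqrt t\,\big)\qquad\text{for }t\geq1 .
\end{equation}
Indeed, the eigenvalues below a fixed small constant are comparable to those of a connected graph of bounded valence with $\BigO(\vol(M))$ vertices \cite{Mantuano}. A spanning tree may be cut into at most $i$ subtrees with $\BigO(\vol(M)/i)$ vertices each. So the $i$th nonzero eigenvalue in this range is at least $c(i/\vol(M))^2$. The larger eigenvalues contribute at most $e^{-c(t-1)}\theta_0(1)$.

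\subsection{Averages over circles}

\begin{theorem}[Zograf, Takhtajan--Teo]\label{Zograf.theorem}
Let $\Sigma$ be a closed connected surface of genus at least two, with a symplectic basis for its homology. Let $\Omega(X)$ be the period matrix of a point $X$ of $\Teich(\Sigma)$. For any $Z$, the function
\[
X\mapsto\log\detp\Delta_0(X)-\log\det\mathrm{Im}\,\Omega(X)-\frac{1}{3\pi}\VR(Z,X)
\]
is pluriharmonic.\qed
\end{theorem}

\noindent
With the renormalized volume of a Schottky handlebody in place of $\VR(Z,X)$, this is Zograf's factorization formula \cite{Zograf,MT}, see \cite{GM} for the statement in terms of volume. The two renormalized volumes are potentials for the same multiple of the Weil--Petersson form \cite{TT,KS}, and so they differ by a pluriharmonic function.

Now let $R\to S$ be any finite cover. Let $D$ be its degree and let $g\leq2D$ be the sum of the genera of its components. Choose a symplectic basis $a_i,b_i$ on each component, and let $L=a_1\wedge\cdots\wedge a_g$. A point $X$ of $\DD$ induces a complex structure on $R$, and hence a Hodge norm on $\bigwedge^gH_1(R;\RR)$. We have $\|L\|_X^{-2}=\det\mathrm{Im}\,\Omega(X)$. Define
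\begin{equation}\label{Definition.f}
f(X)=\log\|L\|_X-\frac{D}{6\pi}V(X).
\end{equation}
For a function $u$ on $\DD$, let $\Avg_Tu(X)$ be the mean of $u-u(X)$ over the circle of radius $T$ about $X$.

\begin{lemma}\label{Average.lemma}
There are positive constants $A_1$ and $a$, independent of $R$, with the following properties. The function $V$ is $A_1$--lipschitz, the function $f$ is $A_1D$--lipschitz, and
\[
\Avg_TV(X)\geq aT\qquad\text{and}\qquad\Avg_Tf(X)\geq-A_1D
\]
for all $X$ in $\Gamma X_0$ and $T\geq1$.
\end{lemma}

\begin{proof}
The logarithm of the Hodge norm of a homology class is $1$--lipschitz. So $\log\|L\|$ is $g$--lipschitz, and the lipschitz bounds follow.

The Laplacian of $V$ on $\DD$ is positive and $\Gamma$--invariant, as it is a multiple of the Weil--Petersson area density. The number of points of $\Gamma X_0$ in a large ball about $X$ is comparable to the area of the ball \cite{EM}. Green's formula then bounds the derivative of $\Avg_TV(X)$ in $T$ below by a positive constant for $T\geq1/2$, and this gives the first inequality.

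Let $\ell(X)$ be the sum of $\log\detp\Delta_0$ over the components of $R$. By Theorem \ref{Zograf.theorem}, the function $2f+\ell$ is harmonic on $\DD$. When $j=0$, both integrands in \eqref{Mellin} are nonnegative, and so $\ell$ is at most a fixed multiple of $D$ on all of $\DD$. At a point $X$ of $\Gamma X_0$, the surface $R$ covers a fixed hyperbolic surface, and so \eqref{SmallTime} and \eqref{LargeTime} give $|\ell(X)|=\BigO(D)$. Since $\Avg_Tf=-\frac12\Avg_T\ell$, the second inequality follows.
\end{proof}

\subsection{A random path}

It is important in the next proposition that $K$ does not depend on the cover.

\begin{proposition}\label{Walk.proposition}
Given $\epsilon>0$, there is a $K$ such that the following holds. Let $R\to S$ be a cover of degree $D$, and let $\Gamma'$ be a subgroup of finite index in $\Gamma$ whose elements lift to $R$. Then there are $K$--bounded elements $v$ of $\Gamma'$, with $V(v)$ arbitrarily large, such that
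\[
|v|\leq\frac4aV(v)\qquad\text{and}\qquad\mah(\tilde v)\geq\Big(\frac1{6\pi}-\epsilon\Big)D\,V(v)
\]
for every lift $\tilde v$.
\end{proposition}

\begin{proof}
Choose $0<\delta<1/4$ with $15A_1\delta\leq a$ and $28A_1\delta\leq a\epsilon$. Large circles equidistribute in $\DD/\Gamma$ \cite{EM}. So there is a $b$ such that, for all large $T$, at most a fraction $\delta$ of the circle of radius $T$ about $X_0$ lies farther than $b$ from $\Gamma X_0$. We take such a $T$ with $T\geq(b+1)/\delta$.

Define a Markov chain $\gamma_0,\gamma_1,\ldots$ on a finite subset of $\Gamma$ as follows. Given $\gamma_j$, consider the points of the circle that lie within $b$ of $\Gamma X_0$ and make an angle at least $\delta$ at $X_0$ with $\gamma_j^{-1}X_0$. Choose $Z$ uniformly among them, and use a fixed rule to choose $\gamma_{j+1}$ with $d(\gamma_{j+1}X_0,Z)\leq b$. Put $X_j=\gamma_1\cdots\gamma_jX_0$.

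The segments $[X_j,X_{j+1}]$ have lengths within $b$ of $T$. For $T$ large, consecutive segments meet at angles at least $\delta/2$, and their union is a uniform quasigeodesic. Fix such a $T$. All products $\gamma_1\cdots\gamma_j$ are then $K$--bounded for some $K$. Nothing so far depends on $R$.

The point $Z$ is excluded from at most a fraction $2\delta$ of the circle. So, for any $\lambda$--lipschitz function $u$, the conditional expectation of $u(X_{j+1})-u(X_j)$ given the past is within
\[
\lambda(4\delta T+b)\leq5\lambda\delta T
\]
of $\Avg_Tu(X_j)$. By Lemma \ref{Average.lemma}, the expected increment of $V$ is at least $2aT/3$, and that of $f$ is at least $-6A_1D\delta T$. The increments are bounded, and so the law of large numbers for martingales applies. Almost surely, for all large $j$,
\[
V(X_j)\geq\frac{aTj}{2}\qquad\text{and}\qquad f(X_j)\geq-7A_1D\delta Tj\geq-\frac\epsilon2D\,V(X_j).
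\]
As $d(X_0,X_j)\leq2Tj$, this and \eqref{Definition.f} give
\begin{equation}\label{NormGrowth}
d(X_0,X_j)\leq\frac4aV(X_j)\qquad\text{and}\qquad\log\|L\|_{X_j}\geq\Big(\frac1{6\pi}-\frac\epsilon2\Big)D\,V(X_j).
\end{equation}

We now pass from norms to eigenvalues. The pairs $(\gamma_j,\Gamma'\gamma_1\cdots\gamma_j)$ form a finite Markov chain. The product of a stationary measure for the $\gamma_j$ with the uniform measure on $\Gamma'\backslash\Gamma$ is stationary for this chain. So we may choose $\gamma_0$ such that the state $(\gamma_0,\Gamma')$ is recurrent. Cutting the path at its returns to this state gives independent and identically distributed elements $w_1,w_2,\ldots$ of $\Gamma'$. The return times have exponential tails.

Fix a lift $\tilde w$ of each $w$ in $\Gamma'$, and let $v_i=w_1\cdots w_i$ and $\tilde v_i=\tilde w_1\cdots\tilde w_i$. Let $G_i$ be the action of $\tilde v_i^{-1}$ on $\bigwedge^gH_1(R;\RR)$. Then
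\[
\|L\|_{v_iX_0}=\|G_iL\|_{X_0}\leq\|G_i\|\,\|L\|_{X_0}.
\]
Since $\tilde v_i$ is symplectic, the logarithm of the spectral radius of $G_i$ is $\mah(\tilde v_i)$. Aoun and Sert \cite{AS} show that, for products of $i$ independent identically distributed invertible matrices with finite second logarithmic moment, the logarithms of the norm and the spectral radius almost surely differ by $o(i)$. They assume no irreducibility. As $V(v_i)$ grows at least linearly in $i$, \eqref{NormGrowth} shows that $v_i$ has the desired properties for all large $i$. Any two lifts of $v_i$ have a common power, and so the choice of lift is immaterial.
\end{proof}

\section{Proof of Theorem \ref{Main.theorem}}

\subsection{The construction}

By a diagonal argument, it suffices to do the following. Given $0<\alpha<1/6\pi$ and $\epsilon>0$ with $\alpha+2\epsilon<1/6\pi$, we find a manifold of injectivity radius at least $1/\epsilon$ for which both ratios are $\alpha+\BigO(\epsilon)$, with a universal implied constant. We make our choices in the following order.

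Let $K$ be given by Proposition \ref{Walk.proposition}. Fix hyperbolic elements $u_1,u_2,u_3$ of $\Gamma$ with distinct repelling fixed points. Their powers are uniformly bounded in our sense, and quadrilaterals in $\DD$ are thin. So there is a $K'$ such that $u_i^p\,v\,u_i^{-p}$ is $K'$--bounded for every $p$ and every $K$--bounded $v$.

Let $r=4/\epsilon$, and let $\Pi$ be given by Lemma \ref{Bounded.lemma} for $K'$ and $r$. Take $n>2r+6$ so large that Theorem \ref{KM.theorem} applies and the systole of $Y$ times $\cosh(n/2)$ exceeds $2r$. Let $M_0$, $W'$, and $\varphi$ be given by Proposition \ref{Acyclic.proposition}. Take a prime $N$ as in Section \ref{Doubling.section} with
\begin{equation}\label{ChoiceOfN}
\frac{A_0(1+\log N)}{N}\leq\epsilon\qquad\text{and}\qquad\frac{8}{aN}\leq\epsilon .
\end{equation}
This determines $W$, the mirror $C$, and the cover $R\to S$. Let $D$ be the degree of this cover, which is also the degree of $W\to W_0$.

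Let $\Gamma'$ be the group of elements of $\Gamma$ having a lift to $R$ that commutes with $\ZZ/N$. It has finite index, as there are only finitely many covers of $S$ of degree $D$ equipped with an action of $\ZZ/N$. Replace each $u_i$ with a power lying in $\Gamma'$.

\begin{claim}
If $h$ in $\Gamma'$ is $K'$--bounded, then $\injrad(P')\geq1/\epsilon$.
\end{claim}

\begin{proof}[Proof of claim]
Lift the metric $\eta$ to $P'$, and consider a loop of $\eta$--length at most $r$. We show that it is null--homotopic.

If the loop meets a gluing layer, then it stays over a region $S\times[n/2,2n]$. Its projection to $Y$ is shorter than the systole, and so it is null--homotopic.

If it lies over the quasifuchsian piece, then it represents an element of $\Pi$ of length at most $r$ in $\qf(Y,hY)$. This element is trivial by Lemma \ref{Bounded.lemma}.

Otherwise it lies in the double of $W'$ along $R'_-$. If it were essential, this double would contain a closed geodesic of length at most $r$. Such a geodesic is too short to cross the collar of $R'_-$. So it lies in a copy of $W'$, contrary to Proposition \ref{Acyclic.proposition}.

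The hyperbolic metric is $2$--bilipschitz to $\eta$, and so its injectivity radius is at least $r/4$.
\end{proof}

Let $v$ be given by Proposition \ref{Walk.proposition}, with $V(v)$ very large, and let $\tilde v$ be a lift commuting with $\ZZ/N$. The old part of $H_1(R;\QQ)$ is the homology of $R'_+$, whose total genus is at most $2D/N$. The eigenvalues of $\tilde v$ have modulus at most $e^{|v|}$. So the old part contributes at most
\[
\frac{2D}{N}|v|\leq\frac{8}{aN}D\,V(v)\leq\epsilon D\,V(v)
\]
to $\mah(\tilde v)$, and we find that
\begin{equation}\label{Surplus}
\mah_\new(\tilde v)\geq\Big(\frac1{6\pi}-2\epsilon\Big)D\,V(v)\geq\alpha D\,V(v).
\end{equation}

Let $u$ be one of the $u_i$ whose repelling point is not fixed by $v$, and let $h_p=u^p\,v\,u^{-p}$. Then $|h_p|=d(u^{-p}X_0,vu^{-p}X_0)$ tends to infinity with $p$. So does $V(h_p)$, by Lemma \ref{Bounded.lemma}. Since $V(h_p)=\VR(u^{-p}X_0,vu^{-p}X_0)$, the differences $V(h_{p+1})-V(h_p)$ are bounded independently of $v$ and $p$. By \eqref{Surplus}, there is then a $p\geq0$ for which $h=h_p$ satisfies
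\begin{equation}\label{Tuning}
V(h)=\frac{\mah_\new(\tilde v)}{\alpha D}+\BigO(1).
\end{equation}

Form $P$ using the lift $\tilde h=\tilde u^p\,\tilde v\,\tilde u^{-p}$, so that $\mah_\new(\tilde h)=\mah_\new(\tilde v)$. By \eqref{ModelVolume} and \eqref{Tuning},
\[
\vol(P,\eta)=\frac{\mah_\new(\tilde h)}{\alpha}+\BigO(1),
\]
with a constant that does not depend on $v$. The hyperbolic volume differs from this by a factor of at most $(1+\epsilon)^3$. So, when $V(v)$ is large enough, we have
\[
\frac{\mah_\new(\tilde h)}{\vol(P)}=\alpha+\BigO(\epsilon)\qquad\text{and}\qquad B\leq\epsilon\,\vol(P),
\]
where $B$ is the constant of Proposition \ref{Necklace.proposition}. That proposition and \eqref{ChoiceOfN} now show that, for all large primes $k$,
\[
\frac{\tor(P_k)}{\vol(P_k)}=\alpha+\BigO(\epsilon)\qquad\text{and}\qquad\frac{\log\reg(P_k)}{\vol(P_k)}=\BigO(\epsilon).
\]
By \eqref{CM}, we also have $\tau(P_k)/\vol(P_k)=\alpha+\BigO(\epsilon)$. The manifold $P_k$ covers $P'$, and so its injectivity radius is at least $1/\epsilon$. This proves the first half of the theorem.

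\subsection{The converse}

This half uses only familiar arguments, compare \cite{Le}. Suppose that $\injrad(M_i)\to\infty$. By \eqref{CM} and the inequality $\tor\geq0$, it suffices to show that
\begin{equation}\label{TwoBounds}
\limsup\frac{\tau(M_i)}{\vol(M_i)}\leq\frac1{6\pi}\qquad\text{and}\qquad\liminf\frac{\log\reg(M_i)}{\vol(M_i)}\geq0 .
\end{equation}

We have $b_1(M_i)\leq\theta_1(t)$ for every $t$, and $p_1(t)\to0$ as $t\to\infty$. So $b_1(M_i)=o(\vol(M_i))$. Now divide \eqref{Mellin} by the volume. The first integral tends to zero, by \eqref{SmallTime} and dominated convergence. When $j=0$, the second tends to $\int_1^\infty p_0(t)\,\mathrm dt/t$, by \eqref{LargeTime}. When $j=1$, its lower limit is at least $\int_1^\infty p_1(t)\,\mathrm dt/t$, by Fatou's lemma. So the upper limit of $\tau/\vol$ is at most the $L^2$--torsion of $\HH^3$ per unit volume. This is the first inequality in \eqref{TwoBounds}.

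For the second, fix $\rho\geq2$ and let $M=M_i$ have injectivity radius greater than $10\rho$. Choose a maximal $\rho$--separated set in $M$, and join the pairs of its points at distance at most $3\rho$ by geodesics. We obtain a connected graph $G$ with $\BigO(e^{-\rho}\vol(M))$ vertices and valence $e^{\BigO(\rho)}$, and the map $G\to M$ is surjective on fundamental groups.

Give $H^1(G;\RR)$ the quotient of the $\ell^2$--norm on cochains. Integration along edges embeds $H^1(M;\ZZ)$ in $H^1(G;\ZZ)$. By the mean value inequality for harmonic forms, this embedding has norm at most a constant $A(\rho)$. The covolume of any subgroup of $H^1(G;\ZZ)$ is the covolume of its preimage in the integral cochains, divided by the covolume of the integral coboundaries. The former is at least one. By Hadamard's inequality, the logarithm of the latter is $\BigO(\rho e^{-\rho}\vol(M))$. So
\[
\log\reg(M)\geq-\,b_1(M)\log A(\rho)-\BigO\big(\rho e^{-\rho}\vol(M)\big).
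\]
Letting $i$ and then $\rho$ tend to infinity gives the second inequality in \eqref{TwoBounds}, and Theorem \ref{Main.theorem} follows.\qed

\end{document}
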